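\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\title{The free energy of the one-matrix model with a complex potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The partition function of the one-matrix model with a complex polynomial potential is an oscillatory integral. Its size has long been expected to be given by a max--min problem for the logarithmic energy. We prove this for every degree and every integration cycle, with no hypothesis on the number of cuts or on regularity. For every potential of degree $d+1$, the prediction holds for at least one of any $d$ consecutive matrix sizes, and $d$ is optimal. For almost every potential it holds along the full sequence. As a consequence we obtain the limiting distribution of the zeros of the partition function. The proof shows that the bilinear form of a complex weight becomes nondegenerate, up to subexponential factors, once one argument is allowed $d-1$ extra degrees.
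\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hankel determinants with complex weights arise as generating functions of maps, as tau functions of Painlev\'e equations, and as partition functions of particles with drift. For a positive weight $e^{-nV}$ on the real line, the determinant of size $n$ is $\exp(-n^2E+o(n^2))$, where $E$ is the minimum of a logarithmic energy \cite{Johansson}. Complete expansions are known under regularity assumptions \cite{BorotG}. When $V$ is complex, every deformation of the contour gives an upper bound of this form. The prediction that the best of these bounds is the true size goes back to David \cite{David}. It is the leading term of the theta-function expansions proposed by Bonnet, David, and Eynard \cite{BonnetDE} and by Eynard and Mari\~no \cite{EynardM}. Here we prove this prediction.

The extremal contours are well understood. Stahl \cite{Stahl} and Gonchar and Rakhmanov \cite{GoncharR} showed that contours with a certain symmetry, the \emph{$S$-property}, attract the zeros of non-Hermitian orthogonal polynomials. For polynomial potentials such contours were constructed by Bertola \cite{Bertola} and, following Rakhmanov \cite{Rakhmanov}, by Kuijlaars and Silva \cite{KuijlaarsS}.

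Less is known about the determinant. In the regular one-cut case it has a full expansion. This was shown by Bleher, Dea\~no, and Yattselev \cite{BleherDY} for cubic potentials, by Bleher, Gharakhloo, and McLaughlin \cite{BleherGM} for quartic potentials, and by Guionnet, Kozlowski, and Little \cite{GuionnetKL} for general polynomials and all even $\beta$. With several cuts, the orthogonal polynomials were analyzed by Bertola and Mo \cite{BertolaM} and, in the cubic case, by Barhoumi, Bleher, Dea\~no, and Yattselev \cite{BarhoumiBDY}. Those results concern regular potentials and degrees at which a theta function is not small. The determinant, however, is the product of the normalizing constants of \emph{all} lower degrees, and these degrees pass through phase transitions and near zeros of the theta function. To our knowledge the leading term has not been established for general potentials.

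Our results have a parallel in the work of Buckingham and Liechty on the $k$-tacnode process \cite{BuckinghamL} (see also \cite{BuckinghamL2}). Their Hankel determinant has a complex weight and is a sum of competing terms indexed by an integer $k$. The usual approximation fails, but it is repaired by allowing a pole of bounded order in the outer parametrix. Moreover, a drift of size $(\log n)/n$ is enough to make one term dominate. We show that similar phenomena occur for every polynomial potential. A pole of order $d-1$ at infinity, that is, $d-1$ extra degrees, removes all exponential cancellation, and so does a perturbation of the potential of size $1/n$. We construct no parametrix, and this is what allows us to include all critical potentials.

To be precise, fix $d\ge2$. After an affine change of variable and up to an additive constant, a polynomial of degree $d+1$ has the form
\begin{equation}
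V(x)\equiv V(x;t):=\frac{x^{d+1}}{d+1}+\sum_{k=1}^{d-1}t_kx^k,\qquad t\in\C^{d-1}.
\end{equation}
For $0\le j\le d$ let $L_j$ be the ray $\arg x=2\pi j/(d+1)$, oriented outward. Fix complex numbers $a_0,\dots,a_d$, not all zero, with $\sum a_j=0$, and let $\gamma:=\sum a_jL_j$. Up to deformation this is the general cycle on which $e^{-V}$ decays. A single curve joining two sectors corresponds to two nonzero coefficients $\pm1$. Define
\begin{equation}\label{Z-def}
Z_{m,n}(t):=\det\left(\int_\gamma x^{j+k}e^{-nV(x)}dx\right)_{j,k=0}^{m-1}
=\frac1{m!}\int_{\gamma^m}\prod_{i<j}(x_i-x_j)^2\prod_{i=1}^m e^{-nV(x_i)}dx_i,
\end{equation}
and set $Z_n:=Z_{n,n}$.

By a \emph{contour} we mean a finite graph $\Gamma\subset\C$ with oriented, piecewise $C^1$ edges, each carrying a nonzero complex multiplicity, such that
\begin{itemize}
\item at each vertex the incoming and outgoing multiplicities have the same sum;
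\item outside some disk, $\Gamma$ with its multiplicities coincides with $\gamma$.
\end{itemize}
By Cauchy's theorem any contour may replace $\gamma$ in \eqref{Z-def}. For a probability measure $\lambda$ set
\begin{equation}
I(\lambda):=\iint\log\frac1{|x-y|}\,d\lambda(x)d\lambda(y)+\int\re V\,d\lambda.
\end{equation}
Let $I(\Gamma)$ be the infimum of $I(\lambda)$ over probability measures on $\Gamma$. The minimizer is the \emph{equilibrium measure} of $\Gamma$. The max--min energy is
\begin{equation}
E(t):=\sup\{I(\Gamma)\mid \Gamma\text{ is a contour}\}.
\end{equation}

\subsection{Results on the free energy}
We first recall the result from the literature on which our analysis rests.

\begin{prop}\label{prop-KS}
{\rm(Existence of $S$-curves \cite[Theorem 2.3]{KuijlaarsS})}.
Fix a noncrossing partition of $\{0,\dots,d\}$ in which some block has at least two elements. Consider the finite unions of $C^1$ arcs that have one component for each such block, this component running to infinity in the sectors of opening $\pi/(d+1)$ around the rays $L_j$ of its block. The supremum of $I$ over these sets is attained at a set $\Gamma_0$ with the following properties. Its equilibrium measure $\mu$ is supported on finitely many bounded analytic arcs, the function
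\begin{equation}\label{Q-def}
Q(z):=\left(\int\frac{d\mu(x)}{z-x}-\frac{V'(z)}2\right)^2
\end{equation}
extends to a polynomial, and the arcs are trajectories of $-Q\,dz^2$ joining zeros of $Q$. Along the arcs, the two normal derivatives of $\int\log|z-x|\,d\mu(x)-\frac12\re V(z)$ are equal (the $S$-property).
\end{prop}

Our first result holds for every potential.

\begin{theo}[The free energy for consecutive sizes]\label{thm-consecutive}
The function $E$ is continuous, and uniformly on compact subsets of $\C^{d-1}$,
\begin{equation}\label{main-limit}
\lim_{n\to\infty}\frac1{n^2}\log\max_{0\le j<d}|Z_{n+j,n}(t)|=-E(t).
\end{equation}
\end{theo}

The number $d$ cannot be reduced. Take $t=0$ and $a_j=e^{2\pi ij/(d+1)}$. Then the $k$th moment vanishes unless $k\equiv d-1\pmod{d+1}$. So $Z_{m,n}$ vanishes unless the residues of $0,\dots,m-1$, counted with multiplicity, are invariant under $j\mapsto d-1-j$. This forces $m\equiv0$ or $m\equiv d$, and the $d-1$ determinants in between are zero. The same example shows that the exceptional set in the next theorem can be nonempty.

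\begin{theo}[The free energy along the full sequence]\label{thm-full}
\leavevmode
\begin{itemize}
\item[(a)] For every $t$ there are $t^{(n)}=t+\bigO(1/n)$ such that $n^{-2}\log|Z_n(t^{(n)})|\to-E(t)$.
\item[(b)] For every compact set $S\subset\C^{d-1}$ and every $\delta>0$ there is $c>0$ such that, for large $n$, the set of $t\in S$ with $\left|n^{-2}\log|Z_n(t)|+E(t)\right|>\delta$ has Lebesgue measure at most $e^{-cn}$. In particular, for almost every $t$,
\begin{equation}
\lim_{n\to\infty}\frac1{n^2}\log|Z_n(t)|=-E(t).
\end{equation}
\end{itemize}
\end{theo}

Theorems \ref{thm-consecutive} and \ref{thm-full} are proven in \S\ref{subsec-consecutive} and \S\ref{subsec-full}, assuming Lemmas \ref{lem-norms} and \ref{lem-main}. They concern the leading term only. We do not obtain the lower-order terms predicted in \cite{BonnetDE,EynardM}.

\subsection{Results on zeros}
Each $Z_n$ is an entire function of $t$. Let $[Z_n=0]$ be the current of integration over its zero set, with multiplicities, and normalize $dd^c$ so that $dd^c\log|f|=[f=0]$.

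\begin{theo}[Distribution of the zeros]\label{thm-zeros}
The function $-E$ is plurisubharmonic, $n^{-2}\log|Z_n|$ converges to $-E$ in $L^1_{\rm loc}(\C^{d-1})$, and
\begin{equation}
\frac1{n^2}[Z_n=0]\longrightarrow dd^c(-E)\quad\text{weakly}.
\end{equation}
\end{theo}

Theorem \ref{thm-zeros} is proven in \S\ref{subsec-zeros}. For $d=2$ it is a statement about the Painlev\'e-II equation. As $\gamma$ varies, $A(s):=\int_\gamma e^{-y^3/3+sy}dy$ runs over all nonzero solutions of Airy's equation. The determinants $\tau_n:=\det(A^{(j+k)})_{j,k=0}^{n-1}$ are, up to scaling, the tau functions of the Airy solutions of the inhomogeneous Painlev\'e-II equation, and their zeros are poles of those solutions \cite{Clarkson}. Since $Z_n(t)=n^{-n^2/3}\tau_n(-n^{2/3}t)$, for every $A$ we obtain the vague limit
\begin{equation}
\frac1{n^2}\sum_{\tau_n(s)=0}\delta_{-s/n^{2/3}}\longrightarrow-\frac1{2\pi}\Delta E.
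\end{equation}

\subsection{Outline and notation}
In \S\ref{sec-proofs} we deduce the three theorems from two lemmas on the bilinear form of the weight. In \S\ref{sec-setup} we construct the extremal contour and prove the first lemma, which is standard potential theory. The second lemma is the main step, and it is proven by contradiction. In \S\ref{sec-cauchy} we estimate the Cauchy transform of a polynomial that is almost orthogonal to too many others. In \S\ref{sec-local} we test this polynomial against its own reflection across the contour. The use of reflection is due to Stahl \cite{Stahl} and Gonchar and Rakhmanov \cite{GoncharR}, who applied it to exactly orthogonal polynomials.

\medskip
\noindent{\it Notation}. We write $\cP_m$ for the polynomials of degree less than $m$. Matrices are set in bold. On a contour, $dx$ includes the multiplicity and $|dx|$ includes its modulus. The symbols $\partial$ and $\bar\partial$ are the Wirtinger derivatives, and $dA$ is area measure.

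We use the following facts about subharmonic functions \cite[Theorems 3.2.12 and 3.2.13]{Hormander}. On a domain, a sequence that is locally bounded above has a subsequence that either tends to $-\infty$ locally uniformly or converges in $L^1_{\rm loc}$ to a subharmonic function. If $f_n\to f$ in $L^1_{\rm loc}$, then the gradients also converge in $L^1_{\rm loc}$, and $\limsup\max_S(f_n-h)\le\max_S(f-h)$ for compact $S$ and continuous $h$. We call the last inequality \emph{Hartogs' lemma}.

\section{Proofs of the main theorems assuming results on the bilinear form}\label{sec-proofs}

Fix $t$, and let $V_n$ be polynomials of degree $d+1$ whose coefficients tend to those of $V$. In \S\ref{sec-setup} we construct a contour $\Gamma$ with $I(\Gamma)=E$. Let $\mu$ be its equilibrium measure, let $\Sigma$ be the support of $\mu$, and set
\begin{equation}
g(z):=\int\log|z-x|\,d\mu(x),\qquad u(z):=g(z)-\tfrac12\re V(z).
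\end{equation}
The function $u$ is constant on $\Sigma$. Adding a real constant $c$ to $V$ and $V_n$ adds $c$ to $E$ and multiplies $Z_{m,n}$ by $e^{-cmn}$. We may therefore assume that $u=0$ on $\Sigma$. With $w:=e^{-nV_n}$ define
\begin{equation}
B(p,q):=\int_\Gamma pqw\,dx,\qquad \|p\|^2:=\int_\Gamma|p|^2|w|\,|dx|.
\end{equation}
Then $|B(p,q)|\le\|p\|\|q\|$. Let $G_m$ be the Gram determinant of $1,x,\dots,x^{m-1}$ for this norm, and set
\begin{equation}
\sigma(j,k):=\min_{p\in\cP_j,\ \|p\|=1}\ \max_{q\in\cP_k,\ \|q\|=1}|B(p,q)|.
\end{equation}

\begin{lem}\label{lem-norms}
Let $m=n+\bigO(1)$. Then
\begin{itemize}
\item[(a)] $\log G_m=-n^2E+o(n^2)$;
\item[(b)] $\dist(x^m,\cP_m)=e^{o(n)}$;
\item[(c)] $\|xp\|\le e^{o(n)}\|p\|$ uniformly for $p\in\cP_m$, and $\|x^j\|\le e^{\bigO(n)}$ uniformly for $j\le m$.
\end{itemize}
\end{lem}

\begin{lem}\label{lem-main}
If $m=n+\bigO(1)$, then $\sigma(m,m+d-1)\ge e^{-o(n)}$.
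\end{lem}

Lemma \ref{lem-norms} is proven in \S\ref{subsec-weighted}, and Lemma \ref{lem-main} in \S\ref{sec-cauchy}--\ref{sec-local}.

\subsection{Proof of Theorem \ref{thm-consecutive} (consecutive sizes)}\label{subsec-consecutive}
The argument is a quantitative form of the classical analysis of singular Hankel matrices \cite{Iohvidov}. Call a sequence \emph{negligible} if it is $\bigO(e^{-cn})$ for some $c>0$.

\begin{proof}[Proof of Theorem \ref{thm-consecutive}]
Set $N:=n+d-1$. We claim that
\begin{equation}\label{square}
\max_{n\le m\le N}\sigma(m,m)\ge e^{-o(n)}.
\end{equation}
If not, all of these $\sigma(m,m)$ are negligible along a subsequence. Pass to a further subsequence along which $n^{-1}\log\sigma(n+j,N)$ converges in $[-\infty,0]$ for each $0\le j<d$. The limit is zero for $j=0$ by Lemma \ref{lem-main}, and it is negative for $j=d-1$. So there is $k=n+j<N$ such that
\begin{equation}\label{k-choice}
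\sigma(k,N)\ge e^{-o(n)}\quad\text{and}\quad\sigma(k+1,N)\text{ is negligible}.
\end{equation}
Choose unit vectors $p\in\cP_{k+1}$ and $r\in\cP_k$ such that $B(p,\cdot)$ has negligible norm on $\cP_N$ and $B(r,\cdot)$ has negligible norm on $\cP_k$.

Let $p_0$ be the orthogonal projection of $p$ onto $\cP_k$. Then $\sigma(k,N)\|p_0\|$ is at most $\|p-p_0\|$ plus a negligible quantity, so $\dist(p,\cP_k)\ge e^{-o(n)}$. The polynomials $x^ip$ all have the same leading coefficient. Lemma \ref{lem-norms} therefore gives
\[
\dist(x^ip,\cP_{k+i})\ge e^{-o(n)},\qquad \|x^ip\|+\|x^ir\|\le e^{o(n)},\qquad 0\le i<N-k.
\]
By removing leading terms fewer than $d$ times, we can write any unit vector $q\in\cP_N$ as
\[
q=q_0+\sum_{i<N-k}c_ix^ip,\qquad q_0\in\cP_k,\qquad \|q_0\|+\sum|c_i|\le e^{o(n)}.
\]
Now $B(r,q_0)$ is negligible. So is $B(r,x^ip)=B(p,x^ir)$, since $x^ir\in\cP_N$. Hence $B(r,\cdot)$ has negligible norm on $\cP_N$. This contradicts \eqref{k-choice} and proves \eqref{square}.

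In an orthonormal basis of $\cP_m$, the matrix of $B$ has all its singular values in $[\sigma(m,m),1]$. Therefore
\[
\sigma(m,m)^mG_m\le\left|\det\big(B(x^j,x^k)\big)_{j,k=0}^{m-1}\right|\le G_m.
\]
With \eqref{square} and Lemma \ref{lem-norms}(a), this shows that
\begin{equation}\label{moving}
\frac1{n^2}\log\max_{0\le j<d}|Z_{n+j,n}(t^{(n)})|\to-E(t)\quad\text{whenever }t^{(n)}\to t.
\end{equation}
Convergence along all convergent sequences implies, by a diagonal argument, that the limit is continuous and that the convergence is locally uniform.
\end{proof}

\subsection{Proof of Theorem \ref{thm-full} (the full sequence)}\label{subsec-full}
Lemma \ref{lem-main} produces a large minor of a rectangular moment matrix. The loop equations then turn this minor into a derivative of $Z_n$ of order $\bigO(n)$.

\begin{proof}[Proof of Theorem \ref{thm-full}]
Set $N:=n+d-1$ and $D:=(d-1)n$. We first show that
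\begin{equation}\label{taylor}
\max_{|\alpha|\le D}\frac{|\partial_t^\alpha Z_n(t)|}{\alpha!}\ge e^{-n^2E(t)-o(n^2)}\quad\text{locally uniformly in }t.
\end{equation}
Since $E$ is continuous, it is enough to prove this along an arbitrary sequence $t^{(n)}\to t$. Let $V_n$ be the corresponding potentials.

Let ${\bf M}$ be the $n\times N$ matrix with entries $B(x^j,x^k)$. Let ${\bf C}_m$ be the triangular matrix whose rows are the coefficients of the first $m$ orthonormal polynomials for $\|\cdot\|$. Then $|\det{\bf C}_m|=G_m^{-1/2}$, and $\|{\bf C}_N^{-1}\|\le e^{\bigO(n)}$ by Lemma \ref{lem-norms}(c). So the product of the $n$ largest singular values of ${\bf C}_N$ is at most $G_N^{-1/2}e^{\bigO(n)}$. By Lemma \ref{lem-main}, all $n$ singular values of ${\bf C}_n{\bf M}{\bf C}_N^{\mathsf T}$ are at least $e^{-o(n)}$. It follows that
\[
\det({\bf M}{\bf M}^*)\ge G_nG_Ne^{-o(n^2)}.
\]
By the Cauchy--Binet formula, some $n\times n$ minor of ${\bf M}$ has modulus at least $e^{-n^2E-o(n^2)}$.

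For a symmetric polynomial $F$ write
\[
\langle F\rangle:=\frac1{n!}\int_{\Gamma^n}F\prod_{i<j}(x_i-x_j)^2\prod_iw(x_i)\,dx_i.
\]
By Andr\'eief's identity the minor equals $\langle s_\lambda\rangle$, where $s_\lambda$ is a Schur polynomial with $|\lambda|\le D$. Set $P_k:=n^{-1}\sum_ix_i^k$, so that $P_0=1$, and give $P_k$ weight $k$. The coefficients of $s_\lambda$ in the power sums have modulus at most one. Hence $s_\lambda$ is a polynomial of weight at most $D$ in the $P_k$, and the moduli of its coefficients sum to at most $(2n)^D$.

Let $F$ be a monomial in the $P_l$ and let $k\ge0$. Integration by parts along $\sum_ix_i^k\,\partial/\partial x_i$ gives
\begin{equation}\label{loop}
\langle P_{k+d}F\rangle=\sum_{i+j=k-1}\langle P_iP_jF\rangle-\sum_{j=1}^{d-1}jt_j^{(n)}\langle P_{k+j-1}F\rangle+\frac1{n^2}\sum_{l\ge1}l\left\langle P_{k+l-1}\frac{\partial F}{\partial P_l}\right\rangle.
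\end{equation}
Every monomial on the right has lower weight than $P_{k+d}F$. If that weight is at most $D$, then the moduli of the coefficients on the right sum to at most $Cn$. After at most $D$ rounds of \eqref{loop}, we have written $\langle s_\lambda\rangle$ as a combination of the quantities
\[
\langle P_1^{\alpha_1}\cdots P_{d-1}^{\alpha_{d-1}}\rangle=(-n^{-2})^{|\alpha|}\partial_t^\alpha Z_n(t^{(n)}),\qquad|\alpha|\le D,
\]
with coefficients of total modulus $e^{\bigO(n\log n)}$. Since also $\alpha!=e^{\bigO(n\log n)}$, this proves \eqref{taylor}.

By \eqref{taylor} and Cauchy's estimate, the maximum of $|Z_n|$ on the polydisk of radius $1/n$ about $t$ is at least $n^{-D}e^{-n^2E(t)-o(n^2)}$. The matching upper bound is \eqref{moving}. This proves (a).

For (b), fix $\eta>0$. Cover $S$ by polydisks of radius $e^{-\eta n}$ that have centers in $S$ and bounded total volume. Consider one of them, with center $t$. Let $\mathcal Z:=e^{-n^2E(t)}$, and let $\mathcal T$ be the Taylor polynomial of $Z_n$ at $t$ of degree $3D$. By Theorem \ref{thm-consecutive} and Cauchy's estimate, the Taylor coefficients are at most $\mathcal Zn^{|\alpha|}e^{o(n^2)}$. Together with \eqref{taylor}, this gives on the polydisk
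\[
|Z_n-\mathcal T|\le\mathcal Ze^{-3\eta Dn+o(n^2)},\qquad\max|\mathcal T|\ge\mathcal Ze^{-\eta Dn-o(n^2)}.
\]
The Remez inequality \cite{BrudnyiG} states that the maximum of a polynomial of degree $k$ on a convex body is at most $(C/\vartheta)^k$ times its supremum on any subset of relative measure $\vartheta$, where $C$ depends only on the dimension. So $|\mathcal T|\ge e^{-\eta Dn}\max|\mathcal T|$ outside a set of relative measure at most $Ce^{-\eta n/3}$. Outside that set,
\[
|Z_n|\ge\mathcal Ze^{-2\eta(d-1)n^2-o(n^2)}.
\]
Take $\eta=\delta/(2d)$ and sum over the polydisks. With the upper bound from Theorem \ref{thm-consecutive} and the continuity of $E$, this gives the measure estimate. Almost everywhere convergence follows from the Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm-zeros} (zeros)}\label{subsec-zeros}
\begin{proof}[Proof of Theorem \ref{thm-zeros}]
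The functions $n^{-2}\log|Z_n|$ are plurisubharmonic and locally uniformly bounded above, and they converge almost everywhere to $-E$. By compactness they converge in $L^1_{\rm loc}$. The limit $-E$ is continuous, so it is plurisubharmonic. Now apply $dd^c$.
\end{proof}

\section{Setup of the extremal contour}\label{sec-setup}

Since $e^{-nV_n}=e^{-m(n/m)V_n}$ and $(n/m)V_n\to V$, it is enough to prove Lemmas \ref{lem-norms} and \ref{lem-main} for $m=n$.

\subsection{Construction of the contour}
Call a noncrossing partition \emph{balanced} if its singletons are the indices with $a_j=0$ and the $a_j$ sum to zero over each block. The unbounded components of any contour define a balanced partition, and their union is one of the sets considered in Proposition \ref{prop-KS}. Enlarging a set can only decrease $I$. Hence $E\le E^*$, where $E^*$ is the largest of the maxima in Proposition \ref{prop-KS} over balanced partitions.

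Let $\Gamma_0$ and $\mu$ attain $E^*$, and define $\Sigma$, $g$, and $u$ from this $\mu$ as in \S\ref{sec-proofs}. Equation \eqref{Q-def} reads $(2\partial u)^2=Q$. We record its consequences.
\begin{itemize}
\item The function $g$ is Lipschitz on $\C$. The measure $\mu$ has bounded density with respect to arclength, and it gives mass $\bigO(\rho)$ to any disk of radius $\rho$.
\item With our choice of constant, the variational conditions \cite{SaffT} are $u=0$ on $\Sigma$ and $u\le0$ on $\Gamma_0$. They hold at every point because $u$ is continuous.
\item The set $\C\setminus\Sigma$ is connected. Indeed, $u$ would vanish identically on a bounded component, whereas $Q\not\equiv0$.
\item Let $b_1,\dots,b_K$ be the distinct zeros of $Q$ on $\Sigma$, and call the other points of $\Sigma$ \emph{regular}. Near a regular point $x_0$ the function $\xi(z):=i\int_{x_0}^z\sqrt Q$ is a conformal coordinate. By the $S$-property,
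\begin{equation}\label{S-prop}
u=|\im\xi|,\qquad\Sigma=\{\im\xi=0\}\qquad\text{near }x_0.
\end{equation}
\end{itemize}

The set $\{u=0\}$ consists of finitely many analytic arcs. So the part of $\{u\le0\}$ in a large disk is a finite cell complex with piecewise analytic edges. The far part of each ray $L_j$ lies in $\{u\le0\}$. For the rays of one block these far parts lie in the same component, since $\Gamma_0\subset\{u\le0\}$.

For each block with at least two elements, join a base point to each of its rays $L_j$ by an edge path. Give this path, together with the far part of $L_j$, the multiplicity $a_j$. Add all the paths and erase the edges of total multiplicity zero. The result is a contour $\Gamma\subset\{u\le0\}$.

Let $\lambda$ be the equilibrium measure of $\Gamma$. Then
\begin{equation}
I(\lambda)-I(\mu)=\iint\log\frac1{|x-y|}\,d(\lambda-\mu)(x)\,d(\lambda-\mu)(y)-2\int u\,d\lambda.
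\end{equation}
Both terms on the right are nonnegative, and the first vanishes only if $\lambda=\mu$ \cite{SaffT}. But $I(\lambda)\le E\le E^*=I(\mu)$. Therefore
\begin{equation}
\lambda=\mu,\qquad\Sigma\subset\Gamma,\qquad E=I(\mu)=\int g\,d\mu.
\end{equation}
By \eqref{S-prop}, near a regular point $\Gamma$ coincides with $\Sigma$ and has a constant nonzero multiplicity.

On the far part of $\Gamma$ we have $u\le-c|x|^{d+1}$ for some $c>0$. Thus for every $C_0>0$ there is $\rho_1$ such that, for $x\in\Gamma$ and large $n$,
\begin{equation}\label{weight-bound}
e^{2ng(x)}|w(x)|\le\begin{cases}e^{o(n)},&|x|\le\rho_1,\\ e^{-n(C_0+|x|)},&|x|>\rho_1.\end{cases}
\end{equation}

\subsection{Weighted polynomials and the proof of Lemma \ref{lem-norms}}\label{subsec-weighted}
Set $\|p\|_\infty:=\max_\Sigma|p|e^{-ng}$. Fix $j\ge0$ and let $\deg p\le n+j$. The maximum principle in the complement of $\Sigma$ gives
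\begin{equation}\label{BW}
|p(z)|\le C_j\|p\|_\infty e^{ng(z)}(1+|z|)^j,\qquad z\in\C,
\end{equation}
where the constant is one if $j=0$.

Suppose $\|p\|_\infty$ is attained at $x_1$. Since $g$ is Lipschitz, \eqref{BW} and Cauchy's estimate give $|p'|\le Cn|p(x_1)|$ within distance $1/n$ of $x_1$. So $|p|\ge|p(x_1)|/2$ on an arc of $\Sigma$ whose length is of order $1/n$. This bounds $\|p\|$ from below, while \eqref{weight-bound} and \eqref{BW} bound it from above. Uniformly for $\deg p\le n+j$ we obtain
\begin{equation}\label{BM}
e^{-o(n)}\|p\|_\infty\le\|p\|\le e^{o(n)}\|p\|_\infty.
\end{equation}

\begin{lem}\label{lem-peak}
For every $z\in\C$ and every $k$ there is a monic polynomial $q$ of degree $k$ such that $|q|\le e^{kg+o(k)}$ on $\C$ and $|q(z)|\ge e^{kg(z)-o(k)}$. The error terms are uniform in $z$.
\end{lem}

\begin{proof}
Choose $x_1,\dots,x_k\in\Sigma$ whose normalized counting measures tend to $\mu$, and fix $\delta>0$. Move each $x_i$ with $|x_i-z|<\delta$ to a nearest point of the circle $|x-z|=\delta$, and let $q$ vanish at the resulting points. Then
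\[
|q(z)|=\prod_i\max(|z-x_i|,\delta),\qquad|q(x)|\le\prod_i(|x-x_i|+\delta).
\]
After taking logarithms and dividing by $k$, the right-hand sides converge uniformly on $\C$ to the corresponding integrals against $\mu$. The first integral is at least $g(z)$, and the second is $g(x)+\bigO(\delta\log(1/\delta))$. Now let $\delta\to0$ slowly.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-norms}]
Part (c) follows from \eqref{BM} because $\Sigma$ is compact. A monic polynomial of degree $n$ has $\|p\|_\infty\ge1$, as we see by letting $z\to\infty$ in \eqref{BW}. With Lemma \ref{lem-peak} and \eqref{BM}, this gives (b).

For (a) we start from
\[
n!\,G_n=\int_{\Gamma^n}\prod_{i\ne j}|x_i-x_j|\prod_i|w(x_i)|\,|dx_i|.
\]
Since $|dx|$ dominates a multiple of $\mu$, Jensen's inequality with respect to $\mu^{\otimes n}$ gives $\log G_n\ge-n^2I(\mu)-o(n^2)$.

For the upper bound, spread mass $1/n$ uniformly over the circle of radius $1/n$ about each $x_i$. The difference between this measure and $\mu$ has nonnegative logarithmic energy. Since $g$ is Lipschitz, it follows that
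\[
\sum_{i\ne j}\log|x_i-x_j|\le2n\sum_ig(x_i)-n^2\int g\,d\mu+\bigO(n\log n).
\]
Integrating with the help of \eqref{weight-bound} completes the proof.
\end{proof}

\section{The Cauchy transform of an almost null vector}\label{sec-cauchy}

Suppose that Lemma \ref{lem-main} fails, so that $\sigma(n,N)$ is negligible along a subsequence, where $N:=n+d-1$. We pass to further subsequences without comment. Let $p\in\cP_n$ be a minimizer in the definition of $\sigma(n,N)$, rescaled so that $\|p\|_\infty=1$. By the Riesz representation theorem there is $s\in\cP_N$ of negligible norm such that the functional
\begin{equation}\label{L-def}
\cL(h):=\int_\Gamma hpw\,dx-\int_\Gamma h\bar s\,|w|\,|dx|
\end{equation}
vanishes on $\cP_N$. By \eqref{BW} and \eqref{BM} there is $c>0$, fixed from now on, such that
\begin{equation}\label{ps-bounds}
|p|\le e^{ng},\qquad|s(x)|\le e^{-cn}e^{ng(x)}(1+|x|)^d.
\end{equation}
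For $z\notin\Gamma$ define $R(z):=\cL\big(1/(x-z)\big)$. If $\deg q\le N$, then $(q(x)-q(z))/(x-z)$ lies in $\cP_N$, and so
\begin{equation}\label{pull-in}
q(z)R(z)=\cL\left(\frac{q(x)}{x-z}\right).
\end{equation}

\subsection{Choice of a regular point}
The functions $n^{-1}\log|p|$ are at most $g$, with equality somewhere on $\Sigma$. We may therefore assume that they converge in $L^1_{\rm loc}(\C)$ to a subharmonic function $g+v$. Here $v\le0$, and $\max_\Sigma v=0$ by Hartogs' lemma.

This maximum might be attained only at the points $b_i$, so we perturb it. Set
\begin{equation}
\Lambda(z):=\sum_{i=1}^K\log|z-b_i|,\qquad\psi:=\Lambda-Kg.
\end{equation}
The function $\psi$ is bounded above, is harmonic off $\Sigma$, and equals $-\infty$ at each $b_i$.

\begin{lem}\label{lem-point}
There are $\epsilon\ge0$ with $K\epsilon<1$, a real number $M$, and a regular point $x_0$ such that $\Psi:=v+\epsilon\psi$ satisfies
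\begin{equation}\label{Psi-max}
\Psi\le M=\Psi(x_0)\quad\text{and}\quad\epsilon\psi-c\le M-\frac c2\qquad\text{on }\C,
\end{equation}
and one of the following holds:
\begin{itemize}
\item[(I)] $v\equiv0$ and $\epsilon=M=0$ (here $\epsilon\psi$ is read as zero);
\item[(II)] $\Psi\le M-(2K\epsilon+\kappa)|u|$ in a neighborhood of $\Sigma$, for some $\kappa>0$.
\end{itemize}
\end{lem}

\begin{proof}
The function $v$ is subharmonic on the connected set $\C\setminus\Sigma$. If it vanishes at one point of this set, then it vanishes almost everywhere, and hence everywhere. In that case (I) holds with any regular $x_0$.

Otherwise $v<0$ off $\Sigma$. For $\epsilon>0$ let $M_\epsilon:=\max_\Sigma(v+\epsilon\psi)$. This maximum is attained at a regular point, and $\Psi\le M_\epsilon$ on $\C$ by the maximum principle.

We claim that $M_\epsilon\to0$ as $\epsilon\to0$. Certainly $M_\epsilon\le\epsilon\sup\psi$. If $M_\epsilon\le-\eta<0$ along a sequence $\epsilon\to0$, then $v\le-\eta$ away from the $b_i$. The submean inequality for $g+v$ extends this bound to the $b_i$, contrary to $\max_\Sigma v=0$. This proves the claim, and so \eqref{Psi-max} holds for small $\epsilon$.

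Fix a circle surrounding $\Sigma$. The maximum of $v$ on it is negative. So there is $\kappa>0$, independent of $\epsilon$, such that $\Psi-M_\epsilon+2\kappa|u|\le0$ on the circle for all small $\epsilon$. This function is subharmonic off $\Sigma$ and nonpositive on $\Sigma$. It is therefore nonpositive inside the circle. Taking $2K\epsilon\le\kappa$ gives (II).
\end{proof}

In case (I) we set $\kappa:=0$. In both cases define
\begin{equation}
\phi:=g+\epsilon\psi=(1-K\epsilon)g+\epsilon\Lambda,\qquad J(z):=\int_\Gamma\frac{e^{-|x|}\,|dx|}{|x-z|}.
\end{equation}
The function $J$ is locally integrable on $\C$ and locally bounded off $\Gamma$.

\subsection{Bounds on the Cauchy transform}

\begin{lem}\label{lem-R}
Uniformly for $z\notin\Gamma$ in compact subsets of $\C\setminus\{b_1,\dots,b_K\}$,
\begin{equation}\label{R-bound}
|R(z)|\le e^{n(M-\phi(z))+o(n)}J(z).
\end{equation}
\end{lem}

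\begin{proof}
Let $q$ be the product of $\prod_i(x-b_i)^{\lceil\epsilon n\rceil}$ and the polynomial of degree $n-K\lceil\epsilon n\rceil$ given by Lemma \ref{lem-peak}. Then $\deg q=n$, and
\[
|q(z)|\ge e^{n\phi(z)-o(n)},\qquad|q(x)|\le e^{n\phi(x)+o(n)}(1+|x|)^K.
\]
The subharmonic functions $n^{-1}\log|p|+\epsilon\Lambda$ converge to $\Psi+(1+K\epsilon)g$, which is at most $M+(1+K\epsilon)g$. Hartogs' lemma therefore gives $|pq|\le e^{n(M+2g)+o(n)}$ on compact sets. By \eqref{ps-bounds} and \eqref{Psi-max}, $|sq|$ satisfies the same bound.

On the far part of $\Gamma$ we use \eqref{ps-bounds} and the second line of \eqref{weight-bound}. Altogether $(|p|+|s|)|qw|\le e^{nM+o(n)}e^{-|x|}$ on $\Gamma$. Now apply \eqref{pull-in}.
\end{proof}

In case (I) we need an exponential improvement of \eqref{R-bound}. This is the only place where the $d-1$ extra degrees are used. The Wronskian below is the one in Laguerre's derivation of differential equations for orthogonal polynomials (see \cite{Magnus}).

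\begin{lem}\label{lem-gain}
In case (I), for every compact set $S\subset\C\setminus\Gamma$ there is $c_S>0$ such that $|R|\le e^{-n(g+c_S)}$ on $S$ for large $n$.
\end{lem}

\begin{proof}
Define
\[
W:=pR'-p'R+nV_n'pR=(pR)'-2p'R+nV_n'pR.
\]
Since $\deg(V_n'p)\le n+d-1=N$, we can apply \eqref{pull-in} to $p$, $p'$, and $V_n'p$. This gives $W(z)=\cL(h_z)$, where
\[
h_z(x):=\frac{p(x)}{(x-z)^2}+\frac{nV_n'(x)p(x)-2p'(x)}{x-z}.
\]
Now $h_zpw$ is the $x$-derivative of $-p^2w/(x-z)$, so the first integral in \eqref{L-def} vanishes. We estimate the second by \eqref{weight-bound}, \eqref{ps-bounds}, and the bound $|p'|\le Cne^{ng}$, which follows from Cauchy's estimate. The result is
\begin{equation}\label{W-small}
|W|\le e^{-cn+o(n)}\quad\text{locally uniformly off }\Gamma.
\end{equation}

Let $\Omega$ be one of the finitely many components of $\C\setminus\Gamma$. On $\Omega$ the functions $n^{-1}\log|R|+g$ are subharmonic, and they are locally at most $o(1)$ by Lemma \ref{lem-R}. If they tend to $-\infty$, or to a strictly negative subharmonic function, then the conclusion holds in $\Omega$ by Hartogs' lemma. By the maximum principle, the only other possibility is that they tend to zero in $L^1_{\rm loc}(\Omega)$.

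Suppose this happens. Since $v\equiv0$, we have $n^{-1}\log|pR|\to0$. Convergence of the gradients gives
\[
\frac{W}{npR}=\frac{R'}{nR}-\frac{p'}{np}+V_n'\longrightarrow V'-4\partial g=-4\partial u.
\]
Both limits hold in $L^1_{\rm loc}(\Omega)$, and $\partial u$ vanishes only at zeros of $Q$. Along a subsequence we conclude that $n^{-1}\log|W|\to0$ almost everywhere in $\Omega$. This contradicts \eqref{W-small}.
\end{proof}

\section{Local analysis}\label{sec-local}

We now construct a holomorphic function $T$ near $x_0$ for which $Tpw\,dx$ has constant phase along $\Gamma$. Its integral has no cancellation, and this will contradict the bounds on $R$.

\subsection{The test function}
Let $\xi$ be the coordinate in \eqref{S-prop}, and let $U:=\{|\xi|<3\rho\}$. We take $\rho$ so small that $\overline U$ contains no $b_i$, that \eqref{S-prop} holds on $U$, and that in case (II) the inequality of Lemma \ref{lem-point} holds on $U$. Define the reflection $z\mapsto z^*$ by $\xi(z^*)=\overline{\xi(z)}$. Then $u(z^*)=u(z)$.

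Choose $\Phi$ holomorphic on $U$ with
\[
\re\Phi=\tfrac12(1-K\epsilon)\re V+\epsilon\Lambda=\phi-(1-K\epsilon)u,
\]
and set $F:=pw\,e^{n(\Phi-M)}$. Since $\re V=2g-2u$, the functions $n^{-1}\log|F|$ converge in $L^1_{\rm loc}(U)$ to the subharmonic function
\[
f:=\Psi-M+(1+K\epsilon)u.
\]
In both cases of Lemma \ref{lem-point},
\begin{equation}\label{f-bound}
f(x_0)=0,\qquad f\le(1-K\epsilon-\kappa)u.
\end{equation}
For a constant $\theta>0$ to be chosen below, define the holomorphic function
\begin{equation}
T(z):=\overline{F(z^*)}\,e^{n\Phi(z)}e^{-\theta n\xi(z)^2}\xi'(z).
\end{equation}
By \eqref{f-bound} and Hartogs' lemma, on compact subsets of $U$ we have
\begin{equation}\label{T-bound}
|T|\le\exp\left(n\big(\phi-\kappa u-\theta\re\xi^2\big)+o(n)\right).
\end{equation}

Let $\chi\ge0$ be a smooth function that equals one for $|\xi|\le\rho$ and vanishes for $|\xi|\ge2\rho$. Let $a\ne0$ be the multiplicity of $\Gamma$ in $U$, oriented by increasing $\xi$. Then
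\begin{equation}\label{positive}
\int_\Gamma\chi Tpw\,dx=a\,e^{nM}\int_{-2\rho}^{2\rho}\chi|F|^2e^{-\theta n\xi^2}d\xi.
\end{equation}

\begin{lem}\label{lem-lower}
The integral on the right of \eqref{positive} is at least $e^{-o(n)}$.
\end{lem}

\begin{proof}
It is enough to show that $\int_{-\delta}^\delta|F|^2d\xi\ge e^{-o(n)}$ for each $\delta\in(0,\rho)$. Suppose instead that this integral is at most $e^{-\eta n}$ along a subsequence, with $\eta>0$.

Fix $z$ in one of the half-disks $\{|\xi|<\delta,\ \pm\im\xi>0\}$, and let $\omega(z)$ be the harmonic measure of the diameter seen from $z$. On the half-disk $|F|\le e^{Cn}$. Since $\log|F|$ is subharmonic, Jensen's inequality on the diameter gives
\[
\limsup\frac1n\log|F(z)|\le-\frac\eta2\omega(z)+C(1-\omega(z)).
\]
As $z\to x_0$ we have $\omega(z)\to1$. So $f\le-\eta/4$ almost everywhere near $x_0$. The submean inequality then gives $f(x_0)<0$, contrary to \eqref{f-bound}.
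\end{proof}

\subsection{Proof of Lemma \ref{lem-main}}
\begin{proof}[Proof of Lemma \ref{lem-main}]
By the Cauchy--Pompeiu formula and Fubini's theorem,
\begin{equation}\label{pompeiu}
\cL(\chi T)=\frac1\pi\int_U\bar\partial\chi(z)\,T(z)R(z)\,dA(z).
\end{equation}
The integrand is supported in the annulus $\rho\le|\xi|\le2\rho$. There \eqref{R-bound} and \eqref{T-bound} give
\begin{equation}\label{TR}
|TR|\le\exp\left(n\big(M-\kappa u-\theta\re\xi^2\big)+o(n)\right)J.
\end{equation}

Let $S$ be the part of the annulus where $|\im\xi|\ge\rho/2$. It is compact and disjoint from $\Gamma$. On $S$ there is $c_1>0$, independent of $\theta$, such that
\[
|TR|\le e^{n(M-c_1+4\theta\rho^2)+o(n)}.
\]
In case (II) this follows from \eqref{TR} with $c_1=\kappa\rho/2$. In case (I) it follows from \eqref{T-bound} and Lemma \ref{lem-gain}. We choose $\theta:=c_1/(8\rho^2)$, so that $|TR|\le e^{n(M-c_1/2)+o(n)}$ on $S$.

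On the rest of the annulus $\re\xi^2\ge\rho^2/2$, and \eqref{TR} gives $|TR|\le e^{n(M-c_1/16)+o(n)}J$. Since $J$ is locally integrable, \eqref{pompeiu} yields
\[
|\cL(\chi T)|\le e^{n(M-c_1/16)+o(n)}.
\]

Finally, $|T|\le e^{n\phi+o(n)}$ on the part of $\Gamma$ in the support of $\chi$. By \eqref{weight-bound}, \eqref{ps-bounds}, and \eqref{Psi-max},
\[
\int_\Gamma\chi|Tsw|\,|dx|\le e^{n(M-c/2)+o(n)}.
\]
By \eqref{L-def}, the last two estimates show that $e^{-nM}\int_\Gamma\chi Tpw\,dx$ is negligible. This contradicts \eqref{positive} and Lemma \ref{lem-lower}, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BarhoumiBDY} A. Barhoumi, P. Bleher, A. Dea\~no, and M. Yattselev, Investigation of the two-cut phase region in the complex cubic ensemble of random matrices, \emph{J. Math. Phys.} {\bf 63} (2022).

\bibitem{Bertola} M. Bertola, Boutroux curves with external field: equilibrium measures without a variational problem, \emph{Anal. Math. Phys.} {\bf 1} (2011).

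\bibitem{BertolaM} M. Bertola and M. Y. Mo, Commuting difference operators, spinor bundles and the asymptotics of orthogonal polynomials with respect to varying complex weights, \emph{Adv. Math.} {\bf 220} (2009).

\bibitem{BleherDY} P. Bleher, A. Dea\~no, and M. Yattselev, Topological expansion in the complex cubic log-gas model: one-cut case, \emph{J. Stat. Phys.} {\bf 166} (2017).

\bibitem{BleherGM} P. Bleher, R. Gharakhloo, and K. McLaughlin, Phase diagram and topological expansion in the complex quartic random matrix model, \emph{Comm. Pure Appl. Math.} {\bf 77} (2024).

\bibitem{BonnetDE} G. Bonnet, F. David, and B. Eynard, Breakdown of universality in multi-cut matrix models, \emph{J. Phys. A} {\bf 33} (2000).

\bibitem{BorotG} G. Borot and A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the multi-cut regime, \emph{Forum Math. Sigma} {\bf 12} (2024).

\bibitem{BrudnyiG} Yu. Brudnyi and M. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR-Izv.} {\bf 7} (1973).

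\bibitem{BuckinghamL} R. Buckingham and K. Liechty, The $k$-tacnode process, arXiv:1709.07141.

\bibitem{BuckinghamL2} R. Buckingham and K. Liechty, Nonintersecting Brownian bridges on the unit circle with drift, arXiv:1707.07211.

\bibitem{Clarkson} P. Clarkson, On Airy solutions of the second Painlev\'e equation, \emph{Stud. Appl. Math.} {\bf 137} (2016).

\bibitem{David} F. David, Phases of the large-$N$ matrix model and non-perturbative effects in 2d gravity, \emph{Nuclear Phys. B} {\bf 348} (1991).

\bibitem{EynardM} B. Eynard and M. Mari\~no, A holomorphic and background independent partition function for matrix models and topological strings, \emph{J. Geom. Phys.} {\bf 61} (2011).

\bibitem{GoncharR} A. Gonchar and E. Rakhmanov, Equilibrium distributions and degree of rational approximation of analytic functions, \emph{Math. USSR-Sb.} {\bf 62} (1989).

\bibitem{GuionnetKL} A. Guionnet, K. Kozlowski, and A. Little, Asymptotic expansion of the partition function for $\beta$-ensembles with complex potentials, preprint (2024).

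\bibitem{Hormander} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem{Iohvidov} I. Iohvidov, \emph{Hankel and Toeplitz Matrices and Forms}, Birkh\"auser, 1982.

\bibitem{Johansson} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, \emph{Duke Math. J.} {\bf 91} (1998).

\bibitem{KuijlaarsS} A. Kuijlaars and G. Silva, S-curves in polynomial external fields, \emph{J. Approx. Theory} {\bf 191} (2015).

\bibitem{Magnus} A. Magnus, Painlev\'e-type differential equations for the recurrence coefficients of semi-classical orthogonal polynomials, \emph{J. Comput. Appl. Math.} {\bf 57} (1995).

\bibitem{Rakhmanov} E. Rakhmanov, Orthogonal polynomials and $S$-curves, \emph{Contemp. Math.} {\bf 578} (2012).

\bibitem{SaffT} E. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Stahl} H. Stahl, Orthogonal polynomials with complex-valued weight function, I and II, \emph{Constr. Approx.} {\bf 2} (1986).

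\end{thebibliography}

\end{document}
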